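\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{ndefn}{Definition}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MTSO}{\mathsf{MTSO}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\title{Stable Moduli Spaces of Surfaces Equipped with Lagrangians}
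\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lagrangian mapping class groups of surfaces satisfy integral homological stability. Their stable homology is that of the fibre product of the Madsen--Tillmann space and algebraic $K$-theory over symplectic $K$-theory. The main ingredient is a complex of surgery data constrained by a Lagrangian, which is contractible although surfaces admit no Whitney trick.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History and Motivation}
Let $S_g$ be an oriented surface of genus $g$ with one boundary circle, let $\Gamma_g$ be its mapping class group relative to the boundary, and put $\Gamma=\bigcup_g\Gamma_g$. Our knowledge of the low degree homology of these groups rests on two theorems:
\begin{enumerate}
\item[i)] The group $H_k(\Gamma_g)$ is independent of $g$ once $g$ is large (Harer \cite{Ha}).
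\item[ii)] There is an equivalence $B\Gamma^+\simeq\Omega_0^\infty\MTSO(2)$. In particular $H^*(\Gamma;\Q)=\Q[\kappa_1,\kappa_2,\dots]$ (Madsen and Weiss \cite{MW}, following work of Tillmann \cite{Ti}).
\end{enumerate}

Let $R$ be $\Z$ or $\F_p$, and let $L_g\le H_1(S_g;R)$ be a Lagrangian for the intersection form. The \emph{Lagrangian mapping class group} is its stabilizer
\[\cL_g=\{f\in\Gamma_g\mid f_*(L_g)=L_g\}.\]
For $R=\Z$ this is the subgroup generated by the Torelli group and the handlebody group. It has infinite index, and it arises in the study of finite type invariants of $3$-manifolds \cite{Le}. For $R=\F_p$ it has finite index, and corresponds to curves with a maximal isotropic subgroup in the $p$-torsion of their Jacobian.

The homology of $\cL_g$ for $R=\Z$ was taken up by Sakasai \cite{Sa}. He computed the abelianization, bounded $H_2$ from below, and discussed the restrictions of the classes $\kappa_i$. To our knowledge the analogues of both i) and ii) have remained open with integral coefficients. We prove them.

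\begin{mthm}
Let $R$ be $\Z$ or $\F_p$. There is a map to the homotopy pullback
\[B\cL_g\longrightarrow \Omega_0^\infty\MTSO(2)\times^h_{B\Sp(R)^+}B\GL(R)^+\]
which is an isomorphism on $H_k(-;\Z)$ whenever $g\ge 2^{k+3}(3k+7)$.
\end{mthm}

The two maps to $B\Sp(R)^+$ come from the action on homology and from the hyperbolic embedding $\GL_g(R)\to\Sp_{2g}(R)$. The group $\cL_g$ is itself a pullback, but the theorem is not formal, since the plus construction does not preserve pullbacks. For instance, the preimage in $\Gamma$ of the trivial subgroup of $\Sp(\Z)$ has first homology of infinite rank, whereas the fibre of $B\Gamma^+\to B\Sp(\Z)^+$ is of finite type.

\subsection{Structures of bounded rank}
Statements i) and ii) are known for surfaces with a map to a fixed background space or with a tangential structure, under suitable hypotheses \cite{CM,RW}. Putman \cite{Pu1} proved stability for the subgroups fixing a homomorphism from $H_1(S_g)$ to a fixed finitely generated abelian group. In such cases the structure sees a part of the homology whose rank is bounded as $g$ grows. A Lagrangian imposes $g$ conditions on a curve in genus $g$, which puts it outside the range of these methods.

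One could also approach $\cL_g$ through the Torelli group. Gaifullin \cite{Ga} recently showed that the rational homology of the Torelli group is finite dimensional and algebraic in a stable range. This makes the computation of Kupers and Randal-Williams \cite{KRW} unconditional, and should give another route to Corollary C below. Similarly, the rational part of Corollary D follows from Putman's theorem on level structures \cite{Pu2}. These computations do not see torsion, and we do not use them.

\subsection{Lagrangians as surgery data}
Our starting point is an idea of Hebestreit and Perlmutter \cite{HP}. In their work on manifolds of odd dimension at least $9$, they equip the even dimensional objects of a cobordism category with Lagrangians. Surgery is then allowed only along spheres whose classes lie in the given Lagrangian. Any two such spheres are algebraically disjoint, so the Whitney trick separates them, and the space of surgery data becomes contractible.

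We impose the same constraint on arcs in a surface. Here algebraically disjoint arcs may well fill the surface, so the Whitney trick needs a substitute. We first remove intersections by sliding arcs over new handles, which violates the constraint. We then continue each arc into a mirror image of the surface. The resulting errors lie in a diagonal submodule. That submodule is a Lagrangian, and we may take it to be the Lagrangian on the new handles.

\subsection{Statement of results}
Let $a_1,b_1,a_2,b_2,\dots$ be the standard symplectic basis of $H=\bigcup_gH_1(S_g;R)$. We take $L_g=\langle a_1,\dots,a_g\rangle$ and put $L=\bigcup_g L_g$ and $\cL=\bigcup_g\cL_g$.

\begin{ndefn}
For $t\ge0$ let $I_t\le H$ be spanned by the $a_i$ with $i>t$, and set
\[\cL^{(t)}=\{f\in\Gamma\mid (f_*-1)(I_t^\perp)\subseteq I_t\}.\]
\end{ndefn}

Thus $\cL^{(t)}$ consists of the mapping classes that preserve $I_t$ and act trivially on $I_t^\perp/I_t$. Since $I_t\le L\le I_t^\perp$, it is a subgroup of $\cL=\cL^{(0)}$. The Main Theorem is deduced from the following two results.

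\begin{thmA}
For every $t\geq 0$ the inclusion $\cL^{(t)}\to\cL$ is an isomorphism on integral homology.
\end{thmA}

\begin{thmB}
The map $H_k(\cL_{g-1};\Z)\to H_k(\cL_g;\Z)$ is an isomorphism for $g\ge\nu(k):=2^{k+3}(3k+7)$.
\end{thmB}

Write $\beta_{4i+1}\in H^{4i+1}(\cL;\Q)$ for the Borel classes of the action on $L$.

\begin{corC}
For $R=\Z$ we have
\[H^*(\cL;\Q)\cong\Q[\kappa_2,\kappa_4,\kappa_6,\dots]\otimes\Lambda[\beta_5,\beta_9,\beta_{13},\dots].\]
This computes $H^k(\cL_g;\Q)$ for $g\ge\nu(k)$.
\end{corC}

\begin{corD}
For $R=\F_p$ and $g\geq\nu(k)$, the inclusion $\cL_g\to\Gamma_g$ is an isomorphism on $H_k(-;\Z_{(p)})$.
\end{corD}

\subsection{Remarks}
The range $\nu(k)$ is exponential. We expect a linear range to hold, but do not prove one.

No theorem of \cite{HP} is used, as none applies in dimension two. Several other ideas are borrowed. Removing intersections by tubing into dual spheres is Norman's trick, and its use after infinite stabilization follows Galatius and Randal-Williams \cite{GRW}. The category in Section \ref{sec:moduli} is Giffen's, and the purely algebraic half of that section is in essence due to Charney and Lee \cite{CL}. The ordered arc complexes are modelled on those used for Harer's theorem \cite{RW,Wa}. Lemma \ref{lem:avoid} is a form of the nerve theorem of Mirzaii and van der Kallen \cite{MvK}. Complexes related to those of Proposition \ref{prop:large} appear in \cite{Pu1}.

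\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and states the results we quote. In Section \ref{sec:moduli} we derive the Main Theorem and its corollaries from Theorems A and B. Section \ref{sec:surgery} reduces Theorem A to the contractibility of a complex of surgery data, which is proved in Section \ref{sec:contr}. Section \ref{sec:stab} contains the proof of Theorem B and is independent of the two sections before it.

\section{Preliminaries on Surfaces and Symplectic Modules}\label{sec:prelim}

\subsection{Surfaces and forms}
Let $S$ be the strip $[0,\infty)\times[0,1]$ with one handle attached inside each square $[i-1,i]\times[0,1]$. We take $S_g$ to be the part over $[0,g]$, so that $\Gamma$ is the compactly supported mapping class group of $S$. The boundary $\partial S$ is a line, and hence $H=H_1(S;R)=H_1(S,\partial S;R)$. We write $H_g=H_1(S_g;R)$. The symbols $a_i,b_i$ denote curves in the $i$-th handle as well as their classes, with $\langle a_i,b_i\rangle=1$. We put $\Sp=\bigcup_g\Sp(H_g)$.

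Every submodule of $H$ below is, for large $m$, the sum of a submodule of $H_m$ and one of $0$, $I_m$ or $H_m^\perp$. So the usual rules for orthogonal complements apply. A finite sequence in a module is \emph{unimodular} if it is a basis of a direct summand.

We use the following standard facts freely (see \cite{FM}). The map $\Gamma_g\to\Sp(H_g)$ is onto. Every isotropic submodule of $H_g$ lies in a Lagrangian. The group $\Sp(H_g)$ is transitive on unimodular vectors. It is also transitive on pairs consisting of an isotropic summand $I$ and an isometry from $I^\perp/I$ to a given symplectic module.

For $x,y\in H$ with $\langle x,y\rangle=0$ there is an element of $\Sp$ given by
\begin{equation}\label{eq:eichler}
E(x,y)(v)=v+\langle x,v\rangle y+\langle y,v\rangle x .
\end{equation}

\begin{lemma}\label{lem:shift}
The endomorphism of $\cL$ which translates supports $h$ squares to the right is the identity on homology.
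\end{lemma}

\begin{proof}
On $\cL_g$ it is conjugate to the inclusion, by a mapping class braiding the first $g$ handles past the next $h$. This mapping class permutes the $a_i$, so it lies in $\cL$.
\end{proof}

\subsection{Arc systems}\label{sub:arcs}
An \emph{arc system} $\alpha$ is a finite set of disjoint, compact, oriented, properly embedded arcs in $S$ whose classes are unimodular in $H$. We write $A\le H$ for the span of these classes and $F$ for the surface obtained by cutting along $\alpha$. Let $\Gamma_\alpha\le\Gamma$ be the group of mapping classes supported away from $\alpha$.

The surface $F$ is connected, since otherwise the arcs would satisfy a linear relation. Its boundary consists of one line and of circles $r_1,\dots,r_s$. We have $H_1(F;R)=A^\perp$, and the classes of the circles form a basis of $\rad A=A\cap A^\perp$. Being the homology of a subsurface, $A$ splits as $A_0\oplus\rad A$ with the form nonsingular on $A_0$. Consequently $(\rad A)^\perp=A+A^\perp$.

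\begin{lemma}\label{lem:realize}
Every $u\in\Sp$ fixing $A$ pointwise is induced by an element of $\Gamma_\alpha$.
\end{lemma}

\begin{proof}
The module $A^\perp/\rad A$ is the homology of $F$ with its boundary circles capped off. After composing with an element of $\Gamma_\alpha$ we may therefore assume that $u$ acts trivially on it. Pushing the circle $r_i$ around a curve $y$ acts on $A^\perp$ by $v\mapsto v\pm\langle y,v\rangle r_i$. Using such maps we may assume that $u$ is trivial on $A^\perp$, and hence on $(\rad A)^\perp$. Then
\[u(v)=v+\sum_{i,j}m_{ij}\langle r_i,v\rangle r_j\]
for a symmetric matrix $(m_{ij})$. This is induced by a product of Dehn twists about curves enclosing one or two boundary circles.
\end{proof}

\subsection{Homological preliminaries}
We need two results from the literature. The first is the homology fibration theorem of McDuff and Segal \cite{MS}; see also \cite{Ti}.

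\begin{theorem}\label{thm:MS}
Let $\mathcal E$ be a functor from a small category $\mathcal C$ to spaces which sends every morphism to an integral homology equivalence. Then for each object $c$, the map from $\mathcal E(c)$ to the homotopy fibre over $c$ of $\operatorname{hocolim}\mathcal E\to B\mathcal C$ is an integral homology equivalence.
\end{theorem}

The second is Betley's vanishing theorem \cite{Be}.

\begin{theorem}\label{thm:betley}
Let $T$ be a covariant functor of finite Eilenberg--Mac Lane degree from finitely generated free $R$-modules to finitely generated $R$-modules, with $T(0)=0$. Then
\[\colim_g H_*(\GL_g(R);T(R^g))=0 .\]
\end{theorem}

Let $U^{(t)}\le\Sp$ be the image of $\cL^{(t)}$. It contains the stable general linear group $\GL(I_t)$, embedded hyperbolically.

\begin{lemma}\label{lem:algebraic}
The inclusions $\GL(I_t)\to U^{(t)}\to U^{(0)}$ are isomorphisms on integral homology.
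\end{lemma}

\begin{proof}
In finite genus put $M=I_t\cap H_g$. The group is then $N\rtimes\GL(M)$, where $N$ is a central extension of $\Hom(H_t,M)$ by the group $\Sigma(M)$ of symmetric tensors in $M\otimes M$. For $(i,j)\ne(0,0)$ the functor
\[M\longmapsto H_i\big(\Hom(H_t,M);H_j(\Sigma(M);\Z)\big)\]
satisfies the hypotheses of Theorem \ref{thm:betley}. The spectral sequences of the two extensions now show that the first inclusion is a homology isomorphism, for every $t$. Since $\GL(I_t)\to\GL(I_0)$ is a homology isomorphism by the argument of Lemma \ref{lem:shift}, so is the second inclusion.
\end{proof}

\section{Moduli Spaces of Surfaces Equipped with Isotropic Submodules}\label{sec:moduli}
In this section we grant Theorems A and B.

\subsection{The category of reductions}

\begin{defn}
The objects of $\cW$ are the finitely generated free $R$-modules with a nonsingular alternating form. A morphism $V\to V'$ is an isotropic summand $I\le V$ together with an isometry $I^\perp/I\cong V'$. Composition is by taking preimages.
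\end{defn}

Every object maps to $0$, and orthogonal sum makes $B\cW$ an $H$-space. Hence $B\cW$ is connected with abelian fundamental group. The line spanned by $a_{g+1}$ defines a morphism $H_{g+1}\to H_g$. Precomposing with these morphisms we form
\[Q(V)=\colim_g\cW(H_g,V),\]
a functor from $\cW$ to sets with an action of $\Sp$. The action on each $Q(V)$ is transitive.

\begin{proposition}\label{prop:fib}
There is a map $B\Sp\to B\cW$ and there are compatible homology equivalences
\[B\cL\longrightarrow\operatorname{hofib}(B\Gamma\to B\cW),\qquad BU^{(0)}\longrightarrow\operatorname{hofib}(B\Sp\to B\cW).\]
\end{proposition}

\begin{proof}
Put $\mathcal E(V)=E\Gamma\times_\Gamma Q(V)$. A corepresentable functor has contractible homotopy colimit, so the same holds for the sequential colimit $Q$. Thus $\operatorname{hocolim}\mathcal E\simeq B\Gamma$.

The submodule $I_t$ defines an element of $Q(H_t)$ with stabilizer $\cL^{(t)}$. The morphism $H_t\to0$ given by $L_t$ therefore induces $B\cL^{(t)}\to B\cL$, which is a homology equivalence by Theorem A. Every morphism to $0$ is isomorphic to one of these. By two-out-of-three, $\mathcal E$ sends all morphisms to homology equivalences, and Theorem \ref{thm:MS} at the object $0$ gives the first map.

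The same argument applies to $E\Sp\times_{\Sp}Q$, with Lemma \ref{lem:algebraic} in place of Theorem A. The natural transformation between the two functors gives the compatibility.
\end{proof}

\subsection{Deduction of the main results}
The groups $\Gamma$ and $\Sp$ are perfect and $\pi_1(B\cW)$ is abelian, so we obtain maps
\[B\Gamma^+\longrightarrow B\Sp^+\longrightarrow B\cW .\]
Let $\Phi_\Gamma$ and $\Phi_{\Sp}$ be the homotopy fibres of $B\Gamma^+$ and $B\Sp^+$ over $B\cW$. Then
\[\Phi_\Gamma\simeq B\Gamma^+\times^h_{B\Sp^+}\Phi_{\Sp}.\]
Acyclic maps are stable under pullback. Proposition \ref{prop:fib} thus gives homology equivalences $B\cL\to\Phi_\Gamma$ and $BU^{(0)}\to\Phi_{\Sp}$.

In particular $\Phi_{\Sp}$ is connected. As the fibre of a map with simply connected source, it is nilpotent and has abelian fundamental group. By Lemma \ref{lem:algebraic} the composite $B\GL(R)\to BU^{(0)}\to\Phi_{\Sp}$ is a homology equivalence. It factors through $B\GL(R)^+$, and the resulting map is a homology equivalence of nilpotent spaces, hence an equivalence. Its composite with the map to $B\Sp^+$ is the hyperbolic map. Together with the theorem of Madsen and Weiss and Theorem B, this proves the Main Theorem.

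For Corollary C we use Borel's computations \cite{Bo}:
\[H^*(\Sp(\Z);\Q)=\Q[x_2,x_6,x_{10},\dots],\qquad H^*(\GL(\Z);\Q)=\Lambda[\beta_5,\beta_9,\dots].\]
Here $x_{4i-2}$ is a component of the Chern character of the Hodge bundle, and it pulls back to a nonzero multiple of $\kappa_{2i-1}$ \cite{Mu}. Hence
\[H^*(\Gamma;\Q)=H^*(\Sp(\Z);\Q)\otimes\Q[\kappa_2,\kappa_4,\dots].\]
The Eilenberg--Moore spectral sequence of the pullback collapses and gives the stated ring.

For Corollary D, the spaces $B\GL(\F_p)^+$ and $B\Sp(\F_p)^+$ are $\Z_{(p)}$-acyclic \cite{Qu,FP}, and the second is simply connected. So the fibre of the hyperbolic map is $\Z_{(p)}$-acyclic, and $\Phi_\Gamma\to B\Gamma^+$ is a $\Z_{(p)}$-homology equivalence. The claim follows since Harer's stable range contains ours.

\section{Surgery on Arcs}\label{sec:surgery}
Fix $t$ and write $I=I_t$ and $G=\cL^{(t)}$. For an arc system $\alpha$ we keep the notation of Section \ref{sub:arcs} and put
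\[G_\alpha=G\cap\Gamma_\alpha,\qquad P=I^\perp+A,\qquad J=I\cap A^\perp=P^\perp .\]
The group $G_\alpha$ preserves $P$ and $J$, and $(f_*-1)(P)\subseteq J$ for $f\in G_\alpha$.

\subsection{A semi-simplicial resolution}\label{sub:res}

\begin{defn}
The arc system $\alpha$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $P$ is a direct summand of $H$, so that $P=J^\perp$, and
\item[(ii)] those classes $r_i$ which do not lie in $J$ are unimodular in $H/J$.
\end{enumerate}
Its \emph{complexity} is the pair $(\operatorname{rank}P/(J+A),\,s)$. Such pairs are ordered lexicographically.
\end{defn}

The empty system is admissible, so Theorem A is a special case of the following.

\begin{theorem}\label{thm:admissible}
If $\alpha$ is admissible, then $G_\alpha\to\cL$ is an isomorphism on integral homology.
\end{theorem}

An admissible system falls under exactly one of four cases:
\begin{enumerate}
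\item[(a)] some $r_i$, say $r_1$, does not lie in $J$;
\item[(b)] all $r_i$ lie in $J$, and $P\ne J+A$;
\item[(c)] all $r_i$ lie in $J$, $P=J+A$, and $s>0$;
\item[(d)] $P=J+A$ and $s=0$.
\end{enumerate}
In the first three cases we cut along further arcs. Let $\ell_0\subset\partial S$ be a compact interval missing $\alpha$. Let $\ell_1$ be a ray on the bottom edge of $S$ missing both $\alpha$ and $\ell_0$. In cases (a) and (c) we take $\ell_0$ on the circle $r_1$. In case (b) we take it in the same component of $\partial S\setminus\alpha$ as $\ell_1$. From now on an \emph{arc} is embedded in $F$ and runs from $\ell_0$ to $\ell_1$. The classes of any two arcs differ by an element of $A^\perp$.

\begin{lemma}\label{lem:w}
In cases (a) and (b) there is an arc $c_*$ whose class $w$ lies in $P$ and is unimodular in $H/(J+A)$.
\end{lemma}

\begin{proof}
In case (a) let $c$ be any arc, so that $\langle r_i,c\rangle=\pm\delta_{1i}$. By admissibility there is an $x\in P$ having the same pairings with the $r_i$. Then $x-c\in(\rad A)^\perp$, so $x\equiv c+y$ modulo $A$ for some $y\in A^\perp$. One of the maps $E(r_1,\pm y)$ sends $c$ to $x$ modulo $A$, and we realize it by Lemma \ref{lem:realize}. The functional $\langle r_1,-\rangle$ vanishes on $J+A$, which gives unimodularity.

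In case (b) the module $J+A=J\oplus A_0$ is a summand, and $P\le(\rad A)^\perp=A+A^\perp$. So some $x\in P\cap A^\perp$ is unimodular in $H/(J+A)$, and hence in $A^\perp/\rad A$. The class of a nonseparating arc is also unimodular there, and $\Gamma_\alpha$ is transitive on such vectors.
\end{proof}

In case (c) we let $c_*$ be any arc, and again write $w$ for its class. Disjoint arcs are called \emph{parallel} if their pairs of endpoints are nested on the line $\partial S$. Parallel arcs are ordered from the innermost to the outermost, and their classes are pairwise orthogonal.

\begin{defn}
Let $Y$ be the simplicial complex whose $p$-simplices are the sets of $p+1$ isotopy classes of arcs that have parallel representatives and are unimodular in $H/A$. The \emph{complex of surgery data} $X\subseteq Y$ is defined as follows.
\begin{itemize}
\item In cases (a) and (b) it is the full subcomplex on the arcs with class in $w+J$.
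\item In case (c) it consists of the simplices that are unimodular in $H/P$.
\end{itemize}
\end{defn}

Isotopies may move endpoints within $\ell_0$ and $\ell_1$. As usual, finitely many classes have representatives realizing all simplices among them at once, and a simplex determines its ordered system of arcs up to isotopy \cite{FM,Wa}. So $X$ is a semi-simplicial set with an action of $G_\alpha$, and the stabilizer of a simplex $\sigma$ is $G_{\alpha\cup\sigma}$. In cases (a) and (b) all surgery data lie in the isotropic submodule $Rw+J$. This is the constraint taken from \cite{HP}.

\begin{theorem}\label{thm:contr}
The complex $X$ is contractible.
\end{theorem}

We postpone the proof to Section \ref{sec:contr}.

\begin{lemma}\label{lem:cut}
For each simplex $\sigma=(c_0,\dots,c_p)$ of $X$ the system $\alpha\cup\sigma$ is admissible. If $p=0$, its complexity is smaller than that of $\alpha$.
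\end{lemma}

\begin{proof}
Denote the data of $\alpha\cup\sigma$ by $A'$, $P'$ and $J'$. Cutting creates $p$ boundary circles between consecutive arcs, with classes $\pm(c_j-c_{j+1})$. In cases (a) and (c) the circle $r_1$ is absorbed into the boundary line. In case (b) there is one further circle, with class $\pm c_0$. All other circles are unchanged.

In cases (a) and (b) the $c_j$ lie in $P$, so $P'=P$ and $J'=J$. The differences $c_j-c_{j+1}$ lie in $J$, and $c_0$ is unimodular in $H/J$. Thus $\alpha\cup\sigma$ is admissible. Moreover $P'/(J'+A')$ is the quotient of $P/(J+A)$ by $w$, which has smaller rank.

In case (c) the module $P'=P\oplus\langle c_0,\dots,c_p\rangle$ is a summand. The classes $r_2,\dots,r_s$ are orthogonal to the $c_j$, so they lie in $J'$. The differences $c_j-c_{j+1}$ are unimodular in $H/P$, and hence in $H/J'$. This proves admissibility. If $p=0$ then $J=J'\oplus Rr_1$, whence $J'+A'=J+A'=P'$, and the number of circles has dropped by one.
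\end{proof}

\subsection{Transitivity}

\begin{lemma}\label{lem:trans}
For each $p\geq 0$ the group $G_\alpha$ has exactly one orbit on the $p$-simplices of $X$.
\end{lemma}

\begin{proof}
Simplices of each dimension exist. To see this, send parallel copies of $c_*$ over distinct distant handles, adding classes $a_i$ in cases (a) and (b) and classes $b_i$ in case (c).

Let $U_A$ be the group of elements of $U^{(t)}$ that fix $A$ pointwise. By \eqref{eq:eichler} it contains $E(x,y)$ whenever $x\in J$, $y\in A^\perp$ and $\langle x,y\rangle=0$. Given two simplices, choose $m\ge t$ such that both of them, together with $\alpha$ and $c_*$, lie in $S_m$. Put $a_j'=a_{m+1+j}$ and $b_j'=b_{m+1+j}$ for $0\le j\le p$. We first move the classes $c_0,\dots,c_p$ of either simplex to a standard sequence using $U_A$.

\emph{Cases (a) and (b).} Choose $y_j\in A^\perp\cap H_m$ with $\langle y_j,c_k\rangle=\delta_{jk}$. The product of the maps $E(a_j',y_j)$ sends $c_j$ to $c_j+a_j'$. The vector $c_j-w$ lies in $J$, so it is orthogonal to $P$. The product of the maps $E(c_j-w,b_j')$ therefore sends $c_j+a_j'$ to $w+a_j'$.

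\emph{Case (c).} Choose $x_j\in J\cap H_m$ with $\langle x_j,c_k\rangle=\delta_{jk}$. The product of the maps $E(x_j,b_j')$ sends $c_j$ to $c_j+b_j'$. The product of the maps $E(a_j',w-c_j)$ sends this to
\[w+b_j'+\sum_km_{jk}a_k'\]
for some scalars $m_{jk}$. These vectors are pairwise orthogonal, so $m_{jk}=m_{kj}$. The substitution $b_j'\mapsto b_j'-\sum_km_{jk}a_k'$ is then an element of $U_A$, and it brings us to $w+b_j'$.

Thus for simplices $\sigma$ and $\sigma'$, some $u\in U_A$ carries the classes of $\sigma$ to those of $\sigma'$. Both systems have connected complement and the same pattern of endpoints. By the classification of surfaces there is an $f\in\Gamma_\alpha$ with $f\sigma=\sigma'$. By Lemma \ref{lem:realize}, the map $f_*^{-1}u$ is induced by some $f'\in\Gamma_{\alpha\cup\sigma}$. Then $ff'$ lies in $G_\alpha$ and sends $\sigma$ to $\sigma'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:admissible}}
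We begin with case (d). Here $H=A\oplus A^\perp$ and $J^\perp=J\oplus A$. So $J$ is a Lagrangian of $A^\perp$, and $G_\alpha$ is its stabilizer in $\Gamma_\alpha$. From $J\le L\le J^\perp$ we get $L=(L\cap A)\oplus J$.

Let $2h$ be the rank of $A$. Since $s=0$, a neighbourhood of $\alpha$ and of a boundary interval containing its endpoints is a boundary connected summand of $S$ of genus $h$. Some $f\in\Gamma$ therefore conjugates $\Gamma_\alpha$ to the group supported to the right of $S_h$. Adjusting $f$ on each of the two summands, we can arrange that $f\in\cL$. Then $f$ conjugates $G_\alpha$ to the translate of $\cL$, and Lemma \ref{lem:shift} applies.

In general we show that $H_d(G_\alpha)\to H_d(\cL)$ is an isomorphism by induction on $d$, and for fixed $d$ by induction on the complexity. The case $d=0$ is trivial, and we may assume that $\alpha$ falls under (a), (b) or (c). Theorem \ref{thm:contr} and Lemma \ref{lem:trans} give a spectral sequence
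\[E^1_{p,q}=H_q(G_{\alpha\cup\sigma_p})\Longrightarrow H_{p+q}(G_\alpha),\]
where $\sigma_p$ is a $p$-simplex of $X$.

For $q<d$, each group in the $q$-th row maps isomorphically to $H_q(\cL)$, by Lemma \ref{lem:cut} and induction. The face maps are inclusions followed by conjugations inside $\cL$, so they become identities. The differentials in such a row are then alternately zero and the identity. Hence $E^2_{p,q}=0$ for $p>0$ and $q<d$.

It follows that the first map in
\[H_d(G_{\alpha\cup\sigma_0})\longrightarrow H_d(G_\alpha)\longrightarrow H_d(\cL)\]
is onto. The composite is an isomorphism, since $\alpha\cup\sigma_0$ has smaller complexity. So the second map is an isomorphism. \qed

\section{Contractibility of the Complex of Surgery Data}\label{sec:contr}
We now prove Theorem \ref{thm:contr}. The arc $c_*$ is a vertex of $X$, so it suffices to show that the inclusion of any finite subcomplex $K\subseteq X$ is nullhomotopic.

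Choose $m\ge t$ such that $\alpha$, $\ell_0$, $c_*$ and representatives of the vertices of $K$ lie in $S_m$. Slide the endpoints on $\ell_1$ to the right. We may then picture each arc as crossing the right edge of $S_m$ and continuing in a thin collar of the bottom edge. Among parallel arcs, inner ones cross the right edge at lower points.

\subsection{Removing intersections}\label{sub:norman}
Choose the representatives so that they realize all simplices of $K$. Isotope $c_*$ so that both of its endpoints are outermost, and put it in general position. It then meets the other arcs in distinct points $x_1,\dots,x_N$ of $S_m$. We number these backwards along $c_*$, so that $x_1$ is closest to the right edge.

Put $n=m+N+1$, and let $Z$ be the part of $S$ over $[m,n]$. Reroute $c_*$ through $Z$, above the collar, so that
\begin{itemize}
\item it crosses the curves $b_{m+1},\dots,b_{m+N}$ once each and in this order, and
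\item the coefficient of $b_n$ in its class is $1$.
\end{itemize}
Call the new arc $\hat c$.

For $j=1,\dots,N$ in turn we perform the following move. Let $c$ be the current arc through $x_j$. Replace it by its band sum $c'$ with the curve $b_{m+j}$, formed along the segment of $\hat c$ from $x_j$ to that curve. This removes the intersection point $x_j$, creates no new intersection with $\hat c$, and changes the class of $c$ by $\pm b_{m+j}$.

The points $x_1,\dots,x_{j-1}$ have already been removed. Hence neither the interior of the segment nor the curve $b_{m+j}$ meets a current arc, and $c'$ misses every arc that $c$ misses. Moreover $c'$ can be pushed off $c$, towards the side of the band. So if $\sigma$ is a current simplex containing $c$, then $\sigma\cup\{c'\}$ consists of parallel arcs.

The classes of $\sigma$ project to those of the original simplex in $H_m$, and none of them involves $b_{m+j}$. Thus $\sigma\cup\{c'\}$ is unimodular in $H/A$. In case (c) it is also unimodular in $H/P$, because $P=(P\cap H_m)\oplus I_m$. The simplicial maps $K\to Y$ before and after the move are therefore contiguous.

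After the last move, $\hat c$ is parallel to all arcs. It is the only one whose class involves $b_n$, so it serves as a cone point. We obtain a nullhomotopy of $K$ in a finite subcomplex $K^+\subseteq Y$.

In case (c) we have $K^+\subseteq X$, and the proof is complete. In cases (a) and (b) we know only that each vertex of $K^+$ has class
\begin{equation}\label{eq:error}
x+z\qquad\text{with } x\in w+(J\cap H_m)\text{ and } z\in H_1(Z;R).
\end{equation}

\subsection{Restoring the Lagrangian condition}
Assume that we are in case (a) or (b). Glue the mirror image $\bar S_n$ of the uncut surface $S_n$ to its right edge. For an arc $c$ from $\ell_0$ to that edge, let $Dc$ be the union of $c$ and its mirror image. It ends on the mirror image $\bar\ell_0$ of $\ell_0$. Reflection followed by reversal of direction defines an isomorphism
\[H_n\longrightarrow H_1(\bar S_n;R),\qquad v\longmapsto\bar v,\]
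which changes the sign of the intersection form. The class of $Dc$ is $c+\bar c$.

Since $w\in P=J^\perp$, there is a Lagrangian $L'\le H_m$ containing both $w$ and $J\cap H_m$. The surface $Z\cup\bar S_n$ has one boundary circle, and
\[\Lambda=\{z+\bar z\mid z\in H_1(Z;R)\}\oplus\overline{L'}\]
is a Lagrangian in its homology. Choose an orientation preserving diffeomorphism from $Z\cup\bar S_n$ to the part of $S$ over $[m,2n]$ which
\begin{itemize}
\item is the identity on the left edge,
\item takes $\bar\ell_0$ to the right edge, and
\item takes $\Lambda$ to $\langle a_{m+1},\dots,a_{2n}\rangle\le J$.
\end{itemize}
The last condition can be met because the mapping class group is transitive on Lagrangians. The boundary arc from the bottom of the left edge to $\bar\ell_0$ goes to the bottom edge.

Using this identification we regard $Dc$ as an arc in $F$. The operation $D$ respects isotopies and takes parallel arcs to parallel arcs. It preserves unimodularity modulo $A$, as one sees by projecting away from the mirror image. If $c$ has the class \eqref{eq:error}, then $Dc$ has class
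\[x+(z+\bar z+\bar x)\in w+J .\]
So $D$ is a simplicial map $K^+\to X$. As $K$ is nullhomotopic in $K^+$, the restriction $D|_K$ is nullhomotopic in $X$.

It remains to compare $D|_K$ with the inclusion of $K$. Let $(c_0,\dots,c_p)$ be a simplex of $K$, ordered from the inside, and let $0\le i\le p$. Consider the arcs
\[c_0,\dots,c_i,\;Dc_i,\dots,Dc_p .\]
The first $i+1$ of them continue along the bottom edge, and $Dc_i$ is formed from a copy of $c_i$ pushed slightly outwards. These arcs are parallel and have classes in $w+J$. They are unimodular modulo $A$, because $c_0,\dots,c_i$ are unimodular in $H_m/A$ and $\bar c_i,\dots,\bar c_p$ are unimodular in the homology of the mirror image. Hence they span a simplex of $X$.

These simplices define a map to $X$ from the standard triangulation of $K\times[0,1]$. It is a homotopy from the inclusion to $D|_K$. This proves Theorem \ref{thm:contr}, and with it Theorem A. \qed

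\section{Homological Stability}\label{sec:stab}
In finite genus there are no spare handles, and we have to find room inside the given surface. Let $\Bbbk$ be the field of fractions of $R$. In this section $F$ is any compact oriented surface of genus $g$ with one boundary circle, and $P$ is any subspace of $H(F)=H_1(F;\Bbbk)$. A complex is \emph{$k$-acyclic} if its reduced integral homology vanishes in degrees at most $k$. For $k=-1$ this means nonempty, and for $k\le-2$ it is no condition.

\subsection{Complexes of handles}
Fix an interval $\ell\subset\partial F$. A \emph{handle} is an orientation preserving embedding $T\colon S_1\to F$ which takes the left edge into $\ell$ and everything else into the interior. We write $a(T)\in H(F)$ for the image of $a_1$.

\begin{defn}
The vertices of the simplicial complex $C(F,P)$ are the isotopy classes of handles $T$ with $a(T)\in P$. A set of vertices spans a simplex if it has disjoint representatives.
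\end{defn}

The vertices of a simplex are ordered along $\ell$. For $P=H(F)$ this is the complex of tethered chains of Hatcher and Vogtmann. We quote their result \cite[Theorem 6.5]{HV}; see also \cite[Section 5.6]{RWW}.

\begin{theorem}\label{thm:HV}
The complex $C(F,H(F))$ is $k$-connected if $g\ge2k+3$.
\end{theorem}

Removing a set $\sigma$ of $j$ disjoint handles leaves a surface $F_\sigma$ of genus $g-j$ with one boundary circle. There is an orthogonal splitting $H(F)=H(\sigma)\oplus H(F_\sigma)$. We abbreviate $C(F_\sigma,P\cap H(F_\sigma))$ to $C(F_\sigma,P)$.

Call $\dim P-g$ the \emph{surplus} of $P$. Removing one handle lowers $\dim P$ by at most two. So it lowers the surplus by at most one, and it does not raise the codimension.

\begin{lemma}\label{lem:cone}
Let $\sigma$ be a set of disjoint handles attached to $\partial F$ outside $\ell$, and suppose that $P\cap H(\sigma)\ne0$. Then $C(F_\sigma,P)\to C(F,P)$ extends over a cone.
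\end{lemma}

\begin{proof}
Let $Z$ be a thin neighbourhood of $\sigma\cup(\partial F\setminus\ell)$, so that $H(Z)=H(\sigma)$. Every line in $H(Z)$ is spanned by a nonseparating curve. Hence $Z$ contains a handle $T$, attached at one end of $\ell$, with $a(T)\in P$. Every simplex of $C(F_\sigma,P)$ can be isotoped off $Z$, so $T$ is a cone point.
\end{proof}

The next lemma moves a cycle off one handle at a time.

\begin{lemma}\label{lem:avoid}
Let $P,P'\le H(F)$ and $k\geq -1$. Form $C(F,P')$ using an interval disjoint from $\ell$. Suppose that
\begin{enumerate}
\item[(i)] $C(F_\tau,P')$ is $(k-p-1)$-acyclic for each $p$-simplex $\tau$ of $C(F,P)$ with $p\ge-1$, and
\item[(ii)] $C(F_\sigma,P)$ is $(k-q)$-acyclic for each $q$-simplex $\sigma$ of $C(F,P')$ with $q\ge1$.
\end{enumerate}
Then $\tilde H_k(C(F,P))$ is generated by the images of the groups $\tilde H_k(C(F_T,P))$, where $T$ runs through the vertices of $C(F,P')$.
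\end{lemma}

\begin{proof}
Consider the double complex generated in bidegree $(p,q)$, for $p,q\ge-1$, by the pairs $(\tau,\sigma)$ of simplices that have disjoint representatives. Take homology in the $\sigma$-direction first. By (i) the total homology vanishes in degrees $p+q\le k-1$.

The other spectral sequence has $E^1_{q,p}=\bigoplus_\sigma\tilde H_p(C(F_\sigma,P))$. Its term $E^1_{-1,k}=\tilde H_k(C(F,P))$ must therefore be killed. The differentials into it come from the terms $E_{q,k-q}$ with $q\ge0$. By (ii) only the one with $q=0$ can be nonzero.
\end{proof}

When applying the lemma repeatedly we always attach the auxiliary handles to the original boundary, outside $\ell$.

\subsection{Acyclicity}
We first treat subspaces of somewhat more than half the dimension.

\begin{proposition}\label{prop:large}
If $P$ has surplus at least $3k+4$, then $C(F,P)$ is $k$-acyclic.
\end{proposition}

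\begin{proof}
We use induction on $k\ge-1$, and for fixed $k$ on the codimension of $P$. Only $\tilde H_k$ is in question. In codimension $0$ we have $g\ge3k+4\ge2k+3$, and Theorem \ref{thm:HV} applies.

Otherwise choose $P'$ containing $P$ as a hyperplane. We apply Lemma \ref{lem:avoid} twice: first to $F$, and then to $F_T$ for a vertex $T$ of $C(F,P')$. Let us check its hypotheses.

On both surfaces the subspace given by $P'$ has surplus at least $3k+4$, and smaller codimension than $P$. This gives (i) for $p=-1$. For $p\ge0$ the surplus after removing $\tau$ is at least $3k+4-(p+1)\geq 3(k-p-1)+4$, so (i) holds by induction on $k$. In (ii) at most $q+2\le3q$ handles have been removed from $F$. The surplus of $P$ is then at least $3(k-q)+4$, so (ii) holds as well.

Thus $\tilde H_k(C(F,P))$ is generated by cycles that avoid two disjoint handles $T,T'$ with $a(T),a(T')\in P'$. The plane spanned by these two classes meets $P$ nontrivially. By Lemma \ref{lem:cone} the cycles bound.
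\end{proof}

A Lagrangian has surplus zero, so it is not covered by this proposition. To reach it we project $P$ to a subsurface, which can raise the surplus.

\begin{theorem}\label{thm:acyclic}
Let $e\ge0$ and $k\ge-1$, and put $u=e+3k+7$. If $\dim P\ge g-e$ and $g\ge(2^{k+3}-2)u$, then $C(F,P)$ is $k$-acyclic.
\end{theorem}

\begin{proof}
For $k=-1$ we have $P\ne0$, so there is a vertex. Let $k\ge0$ and argue by induction, so that again only $\tilde H_k$ is in question. Put $h=e+3k+4$.

We claim that hypothesis (ii) of Lemma \ref{lem:avoid} holds on every surface obtained from $F$ by removing at most $h$ handles, whatever $P'$ is. We may assume that $1\le q\le k+1$. The total number of handles removed is then
\[j\le h+q+1\le2u .\]
The parameter $e$ is replaced by $e+j$, and in degree $k-q$ the parameter $u$ is replaced by
\[u'=e+j+3(k-q)+7\le2u .\]
The remaining genus satisfies
\[g-j\ge(2^{k+3}-4)u\ge(2^{k-q+3}-2)u' ,\]
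so the claim follows by induction.

Now apply Lemma \ref{lem:avoid} $h$ times, taking for $P'$ the whole homology. Hypothesis (i) holds by Theorem \ref{thm:HV}, since $g-h\ge2k+3$. We find that $\tilde H_k(C(F,P))$ is generated by cycles in the complexes $C(F_\sigma,P)$, where $\sigma$ consists of $h$ handles. If $P\cap H(\sigma)\ne0$, such a cycle bounds by Lemma \ref{lem:cone}.

Otherwise $P$ projects isomorphically onto a subspace $P'\le H(F_\sigma)$. Its surplus is at least
\[(g-e)-(g-h)=3k+4 .\]
By Proposition \ref{prop:large}, hypothesis (i) holds for this $P'$, so we can apply the lemma once more on $F_\sigma$. The cycle is then homologous to a sum of cycles, each of which also avoids a handle $T$ with $a(T)\in P'$. By the definition of $P'$, some nonzero vector of $P$ lies in $H(\sigma)\oplus H(T)$. Lemma \ref{lem:cone} finishes the proof.
\end{proof}

\subsection{Proof of Theorem B}
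The rest is the standard argument, as in \cite{HV,RWW}. Let $g\ge\nu(k)$ and put $C=C(S_g,L_g\otimes\Bbbk)$, with $\ell$ the right edge. By Theorem \ref{thm:acyclic} with $e=0$, this complex is $k$-acyclic.

For a simplex $\sigma=(T_0,\dots,T_p)$ we have
\[L_g=\langle a(T_0),\dots,a(T_p)\rangle\oplus\big(L_g\cap H_1((S_g)_\sigma;R)\big),\]
and the second summand is a Lagrangian of the complement. By the classification of surfaces and transitivity on Lagrangians, $\cL_g$ is transitive on $p$-simplices, with stabilizer $\cL_{g-p-1}$. We obtain a spectral sequence
\[E^1_{p,q}=H_q(\cL_{g-p-1}),\qquad p\ge-1,\]
which converges to zero for $p+q\le k$.

The faces of the standard simplex are carried to one another by mapping classes that braid its handles. These lie in $\cL_g$ and commute with the stabilizer. So all face maps induce the stabilization map. The differential leaving $E^1_{p,q}$ is therefore stabilization for $p$ even and zero for $p$ odd.

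We induct on $k$. For $q<k$ and $p+q\le k+1$ we have
\[g-p-1\ge\nu(k)-(k-q+2)\ge\nu(q),\]
so $E^2_{p,q}=0$. No higher differential can then hit $E^2_{-1,k}$ or $E^2_{0,k}$, and both groups vanish. They are the cokernel and the kernel of $H_k(\cL_{g-1})\to H_k(\cL_g)$. \qed

\begin{thebibliography}{RWW}

\bibitem[Be]{Be} S. Betley, \emph{Homology of $Gl(R)$ with coefficients in a functor of finite degree}, J. Pure Appl. Algebra 80 (1992).

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[CL]{CL} R. Charney and R. Lee, \emph{On a theorem of Giffen}, Michigan Math. J. 33 (1986).

\bibitem[CM]{CM} R. Cohen and I. Madsen, \emph{Surfaces in a background space and the homology of mapping class groups}, Proc. Sympos. Pure Math. 80, Part 1 (2009).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

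\bibitem[FP]{FP} Z. Fiedorowicz and S. Priddy, \emph{Homology of Classical Groups over Finite Fields and their Associated Infinite Loop Spaces}, Lecture Notes in Math. 674, Springer, 1978.

\bibitem[Ga]{Ga} A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).

\bibitem[Ha]{Ha} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[HP]{HP} F. Hebestreit and N. Perlmutter, \emph{Cobordism categories and moduli spaces of odd dimensional manifolds}, Adv. Math. 353 (2019).

\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).

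\bibitem[KRW]{KRW} A. Kupers and O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

\bibitem[Le]{Le} J. Levine, \emph{The Lagrangian filtration of the mapping class group and finite-type invariants of homology spheres}, Math. Proc. Cambridge Philos. Soc. 141 (2006).

\bibitem[MS]{MS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).

\bibitem[Mu]{Mu} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in: Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem[MvK]{MvK} B. Mirzaii and W. van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. 7 (2002).

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Pu1]{Pu1} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).

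\bibitem[Pu2]{Pu2} A. Putman, \emph{The stable cohomology of the moduli space of curves with level structures}, arXiv:2209.06183.

\bibitem[Qu]{Qu} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

\bibitem[RW]{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).

\bibitem[RWW]{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017).

\bibitem[Sa]{Sa} T. Sakasai, \emph{Lagrangian mapping class groups from a group homological point of view}, Algebr. Geom. Topol. 12 (2012).

\bibitem[Ti]{Ti} U. Tillmann, \emph{On the homotopy of the stable mapping class group}, Invent. Math. 130 (1997).

\bibitem[Wa]{Wa} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, in: Handbook of Moduli III, International Press, 2013.

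\end{thebibliography}

\end{document}
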